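# Non-equilibrium fluctuations of non-gradient exclusion processes in dimensions d ≤ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the central limit theorem around the hydrodynamic limit for the speed-change exclusion process, out of equilibrium and without the gradient condition. It holds for all nondegenerate finite-range rates in dimension 1, and for all such rates invariant under $x\mapsto-x$ in dimensions 2 and 3. We also obtain the optimal mean-square rate $N^{-d}$ in the hydrodynamic limit. The main tool is a fluctuation–dissipation decomposition of the current whose remainder at scale $\ell$ is $O(\ell^{-3d/2-3+\gamma})$ in $L^p$, for any $p<\infty$ and $\gamma>0$.

## 1. Introduction

### 1.1 The model

On $\{0,1\}^{\mathbb Z^d}$ let $\mathcal L=\sum_b c_b\pi_b$. The sum is over nearest-neighbour bonds, and $\pi_bf(\eta)=f(\eta^b)-f(\eta)$, where $\eta^b$ exchanges the two occupations on $b$. As in [FUY, FGW], the rates are translation invariant and of finite range, $1\le c_b\le c_+$, and $c_{x,y}$ does not depend on $\eta_x,\eta_y$. The Bernoulli measures $\mathrm{Ber}_\rho$, with expectations $E_\rho$, are reversible. Write $\chi=\rho(1-\rho)$, $\tau_x$ for translations, and $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$.

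For an $\mathbb R^d$-valued local function $G$ put
$$\mathsf dG=\Big(\pi_{0,e_i}\sum_x\tau_xG\Big)_{i\le d},\qquad \xi^0=\big((\eta_0-\eta_{e_i})e_i\big)_{i\le d},\qquad \mathcal E_\rho(\xi,\xi')=\tfrac12\sum_iE_\rho[c_{0,e_i}\,\xi_i\otimes\xi_i'].$$
The mobility $\sigma(\rho)$ is the infimum over $G$ of the quadratic forms $\mathcal E_\rho(\xi^0+\mathsf dG,\xi^0+\mathsf dG)$. The diffusion matrix is $D=\sigma/\chi$.

Let $\eta(t)$ be the process with generator $N^2\mathcal L$ on the discrete torus $\mathbb T_N^d$. Fix $T>0$ and a smooth $\rho_0:\mathbb T^d\to(0,1)$, and let $\rho(t,\cdot)$ be the smooth solution of
$$\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho),\qquad \rho(0)=\rho_0 .$$
Let $\nu_t^N$ be the product measure with densities $\rho(t,x/N)$, and let $\rho^N_t=N^{-d}\sum_x\eta_x(t)\delta_{x/N}$. Define
$$Y_t^N(\phi)=N^{-d/2}\sum_x\phi(x/N)\big(\eta_x(t)-\rho(t,x/N)\big),\qquad \mathcal A_t\phi=D(\rho(t)):\nabla^2\phi .$$

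### 1.2 Previous results

Funaki, Uchiyama and Yau [FUY] proved the hydrodynamic limit by Varadhan's non-gradient method [V]. Funaki [F] proved the central limit theorem in equilibrium. Funaki, Gu and Wang [FGW] obtained a mean-square rate $N^{-\kappa}$ with a small $\kappa>0$, and remarked that the optimal exponent should be $d$. The subsequent works [GY, GZ] treat relaxation and quadratic fields in equilibrium.

Out of equilibrium, the central limit theorem is a long-standing problem; see [KL, Ch. 11]. Beyond models with special structure such as duality, it was proved:

- by Chang and Yau [CY], for one-dimensional gradient Ginzburg–Landau models;
- by Jara and Menezes [JM], for weakly asymmetric simple exclusion in $d\le3$;
- by Landim and Sethuraman [LS], for gradient speed-change exclusion in $d\le 3$.

The convergence in [LS] is in $L^1$ in time, and their entropy bounds are $N^{1/3+\gamma}$, $N^{4/5}$ and $o(N^{3/2})$ in $d=1,2,3$. They list the non-gradient case as open. To my knowledge it was open even for $d=1$.

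### 1.3 Results

Let $f^\vee(\eta)=f((\eta_{-x})_x)$. We assume throughout:

**(H)** Either $d=1$, or $c_b^\vee=c_{-b}$ for every bond $b$.

**Theorem 1.** *Let $d\le3$.*

*(a) Suppose the initial laws satisfy $H(\mu^N|\nu_0^N)=o(N^{d/2})$, and $Y_0^N\to Y_0$ in law in some $H^{-m}(\mathbb T^d)$. Then $Y^N$ converges in law in $D([0,T],\mathcal D'(\mathbb T^d))$ to the solution of*
$$\partial_tY=\mathcal A_t^*Y+\nabla\cdot\big(\sqrt{2\sigma(\rho)}\,\dot{\mathcal W}\big),$$
*where $\dot{\mathcal W}$ is an $\mathbb R^d$-valued space-time white noise independent of $Y_0$.*

*(b) Suppose $\mu^N=\nu_0^N$. Put $\beta=0$ for $d\le2$ and $\beta=5/4$ for $d=3$. For all large $\alpha$ and all $\gamma>0$,*
$$\sup_{t\le T}\mathbb E\|\rho^N_t-\rho(t)\|_{H^{-\alpha}}^2\le CN^{-d},\qquad \sup_{t\le T}H\big(\mathrm{Law}\,\eta(t)\,\big|\,\nu_t^N\big)\le CN^{\beta+\gamma}.$$

The rate $N^{-d}$ is optimal. The restriction $d\le3$ is necessary for this centering: even for simple exclusion, the mean profile in general differs from $\rho$ by order $N^{-2}$. I do not treat rates without inversion symmetry in $d=2,3$.

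Let $j=(j_i)_{i\le d}$ be the symmetrized current, $j_i=\frac12(1+\tau_{-e_i})[c_{0,e_i}(\eta_0-\eta_{e_i})]$. Put $s_*=3d/2+3$, and fix a compact interval $I\subset(0,1)$. The next result holds in every dimension.

**Theorem 2.** *Let $s_*-1<s<s_*$, $4\le p<\infty$ and $m_0\in\mathbb N$. There are integers $a_k\le\ell_k$ with $2\le \ell_{k+1}/\ell_k\le C$, and $\mathbb R^d$-valued local functions $r_k,F_k,g_{k,i}$ depending smoothly on $\rho\in I$, such that $r_0=j$ and*
$$r_k+\mathcal LF_k=\sum_i(\tau_{a_ke_i}-\tau_{-a_ke_i})g_{k,i}+r_{k+1}.\tag{1}$$
*All functions in (1) are supported in $\Lambda_{\ell_k}$. For $m\le m_0$, with norms taken under $\mathrm{Ber}_\rho$,*
$$\|\partial_\rho^mr_k\|_p+\|\partial_\rho^mg_{k,i}\|_p+\ell_k^{-2}\|\partial_\rho^mF_k\|_p+\ell_k^{-d/2-1}\sum_b\|\pi_b\partial_\rho^mF_k\|_q\le C\ell_k^{-s+md/2}.\tag{2}$$
*Here $q>2$ depends only on $s$ and $d$. For $d\ge2$, $r_k$ and $F_k$ are odd under $\vee$, and $g_{k,i}$ is even.*

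### 1.4 Method and inputs

The exponent $s_*$ is the scaling dimension of $|\nabla\rho|^2\nabla\rho$, the first odd term in the gradient expansion of the current that is not a total derivative. This heuristic is known in physics; see [YWSW]. Section 2 makes it rigorous by a compactness iteration in the style of Avellaneda and Lin [AL]. Homogenization was combined with chaos expansions for this model in [GY].

The fast decay in (2) lets us use correctors of range $N^{1/(d+1)}$ in the corrected local equilibrium of [FUY] (Section 3). Section 4 proves a replacement inequality relative to this non-product measure, using flows as in [JM]. Section 5 closes the estimate by a pathwise Gronwall argument, and Section 6 proves Theorem 1.

Let $\mathcal L_\Lambda=\sum_{b\subset\Lambda}c_b\pi_b$, and let $P_t,P_t^\Lambda$ be the semigroups of $\mathcal L,\mathcal L_\Lambda$. Besides textbook tools we use three known facts.

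**(I1)** $D$ is smooth and uniformly elliptic [B].

**(I2)** In a cube of side $\ell$, with the particle number and the exterior fixed, $\mathcal L_\Lambda^{-1}$ on mean-zero functions has norm at most $C\ell^2$ in $L^2$ and $C\ell^2\log\ell$ in $L^\infty$ ([LY]; [FGW, App. B]).

**(I3)** Let $j^0$ be the current for $c\equiv1$. For every $\theta>0$ there is a local $F$ such that, for all large cubes $\Lambda$ and all $\rho\in I$,
$$|\Lambda|\,E_\rho[\bar w\cdot(-\mathcal L_\Lambda)^{-1}\bar w]\le\theta .$$
Here $\bar w$ is the average of the translates of $w=j-D(\rho)j^0+\mathcal LF$ supported in $\Lambda$. See [FUY, Lemma 2.1, Cor. 5.1] or [FGW, §6.6]. There $D$ is evaluated at the empirical density, which by continuity may be replaced by $\rho$.

## 2. The decomposition of the current

All estimates in this section are uniform in $\rho\in I$. Write $f=\sum_Af_A\bar\eta_A$, where $\bar\eta_A=\prod_{x\in A}(\eta_x-\rho)$, and call $|A|$ the degree. Let $\mathsf E_R$ be conditional expectation given $\eta|_{\Lambda_R}$. By hypercontractivity, the projection $\Pi_{\le n}$ onto degrees at most $n$ is bounded from $L^2$ to every $L^p$, $p<\infty$.

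### 2.1 Localization and homogenization

The first lemma is a version of the cutoff estimate of [JLQY].

**Lemma 3.** *If $f$ is supported in $\Lambda_R$, $\ell$ is large and $t\le\ell^2$, then $\|(1-\mathsf E_{R+n\ell})P_tf\|_p\le Ce^{-cn}\|f\|_p$ for $n\ge0$. The same holds for $P_t^\Lambda$.*

*Proof.* By interpolation with $L^\infty$ and a limit in $\Lambda$, it suffices to treat $p=2$ and finite $\Lambda$. Let $\operatorname{rad}A=\max_{x\in A}|x|_\infty$ and $w(A)=\exp((\operatorname{rad}A-R)_+/\ell)$. Let $W$ and $W_b$ multiply $\bar\eta_A$ by $w(A)$ and $w(A\cup b)$ respectively. Then $W_b$ commutes with $\pi_b$, and finite range gives $\|W_bc_bW_b^{-1}-c_b\|\le C/\ell$. For $g=WP_t^\Lambda f$,
$$-\frac d{dt}\|g\|_2^2=\sum_{b\subset\Lambda}\big\langle W_bc_bW_b^{-1}\,\pi_b(W_bW^{-1}g),\ \pi_b(W_b^{-1}Wg)\big\rangle .$$

Both gradients differ from $\pi_bg$ by at most $C\ell^{-1}\|\Pi_bg\|_2$, where $\Pi_b$ projects onto the sets with $|A\cap b|=1$ and $\operatorname{rad}(A\cup b)>\operatorname{rad}A$. For such a set, the exchanged set $A^b$ has a unique farthest point, and that point lies in $b$. Comparing $g_A$ with $g_{A^b}$ gives
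$$\sum_{b\subset\Lambda}\|\Pi_bg\|_2^2\le4d\|g\|_2^2+2\sum_{b\subset\Lambda}\|\pi_bg\|_2^2 .$$
Since $c_b\ge1$, Young's inequality gives $\frac d{dt}\|g\|_2^2\le C\ell^{-2}\|g\|_2^2$. As $Wf=f$, the lemma follows. ∎

Let $\mathfrak F=\bigoplus_nL^2_{\rm sym}(\mathbb R^{nd},dx/n!)$. For a scale $a$, define the isometry $\iota:L^2(\mathrm{Ber}_\rho)\to\mathfrak F$ by
$$(\iota f)_n(x_1,\dots,x_n)=(\chi a^d)^{n/2}f_{\{\lfloor ax_1\rfloor,\dots,\lfloor ax_n\rfloor\}},$$
with value $0$ if two of the sites coincide. Let $p_t=e^{tD(\rho):\nabla^2}$ and $\bar P_t=\bigoplus_np_t^{\otimes n}$.

**Lemma 4.** *For fixed $R,t>0$, $\ \|(\iota P_{ta^2}-\bar P_t\iota)\mathsf E_{Ra}\|_{L^2\to\mathfrak F}\to0$ as $a\to\infty$.*

*Proof.* We argue along sequences $a\to\infty$, $\rho_a\to\rho$.

*Strong convergence.* For Schwartz $\varphi$ put $Z(\varphi)=(\chi a^d)^{-1/2}\sum_x\varphi(x/a)\bar\eta_x$. In equilibrium, $Z(\varphi')$ at time $0$ and $Z(\varphi)$ at time $ta^2$ converge jointly to Gaussians with covariance $\langle\varphi',p_t\varphi\rangle$.

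This is the theorem of [F], whose proof is uniform in the density, as we recall. Apply Dynkin's formula, on the diffusive time scale, to
$$Z(\varphi_u)+(\chi a^{d+2})^{-1/2}\sum_x\nabla\varphi_u(x/a)\cdot(\tau_xF-EF),\qquad\varphi_u=p_{t-u}\varphi,$$
with $F$ from (I3). The second term is $O(1/a)$ in $L^2$. By (I3) and the Kipnis–Varadhan inequality [KL, App. 1.6], the integrated drift has second moment at most $C\theta+o(1)$. The martingale has vanishing jumps and an asymptotically deterministic bracket. Let $\theta\to0$; stationarity fixes the variance.

Now put $e_a(\varphi)=\prod_x(1+\mathrm i(\chi a^d)^{-1/2}\varphi(x/a)\bar\eta_x)$. In $L^2$ it equals $\exp(\mathrm iZ(\varphi)+\|\varphi\|_2^2/2)+o(1)$. Also $\iota e_a(\varphi)$ converges to $((\mathrm i\varphi)^{\otimes n})_n$, and these vectors are total in $\mathfrak F$. So the Gaussian limit says that $\iota P_{ta^2}\iota^*\to\bar P_t$ weakly. The same statement at time $2t$ gives convergence of norms, and hence strong convergence.

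*Compactness.* Let $\|f\|_2\le1$, with $f$ supported in $\Lambda_{Ra}$, and put $g=P_{ta^2}f$. Then $\sum_b\|\pi_bg\|_2^2\le Ca^{-2}$. We make three approximations, each with an arbitrarily small error uniformly in $a$.

First, by Lemma 3, replace $g$ by $\mathsf E_{R'a}g$ with $R'$ large.

Second, truncate the degree. Take a shift $z$ along an axis, of length $O(R'a)$, that moves $\Lambda=\Lambda_{R'a}$ off itself. The map $(A,x)\mapsto(A\setminus x)\cup\{x+z\}$ is injective on pairs $x\in A\subset\Lambda$. With the moving particle lemma this gives
$$\sum_{A\subset\Lambda}|A|\chi^{|A|}g_A^2\le2\|g\|_2^2+2\sum_{x\in\Lambda}\|\pi_{x,x+z}g\|_2^2\le C(R').$$

Third, average over permutations inside boxes of side $\theta a$. By (I2) and tensorization the error is $O(\theta)$.

The resulting kernels have bounded degree and support, and are constant on products of boxes outside a set of vanishing measure. So the sequence $\iota g$ is precompact.

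Finally, suppose $\iota f\rightharpoonup\mathsf f$. Strong convergence and self-adjointness give $\iota g\rightharpoonup\bar P_t\mathsf f$, and precompactness makes this convergence strong. Also $\bar P_t\iota f\to\bar P_t\mathsf f$, because $p_t$ restricted to a box is compact with norm less than $1$. ∎

### 2.2 One step of contraction

For a large exponent $J$ define
$$\|f\|_{(a)}=\|f\|_p+\sup_{R\ge1}R^J\|f-\mathsf E_{Ra}f\|_p .$$
For a symmetric polynomial $Q$ in $n$ points of $\mathbb R^d$, define the moment
$$\mathfrak m_Q(f)=a^{-nd/2}\sum_{|A|=n}Q(A/a)f_A .$$
Cauchy–Schwarz on dyadic shells gives $|\mathfrak m_Q(f)|\le C\|f\|_{(a)}$ when $J>nd/2+\deg Q$. Let $\mathcal P$ be the finite-dimensional direct sum, over $n\ge0$, of the spaces of such $Q$ with $nd/2+\deg Q<s_*$.

**Lemma 5.** *Let $J$ be large. There is $C$ such that, for all large $M$ and $a\ge a_0(M)$, every $f$ with $\mathfrak m_Q(f)=0$ for all $Q\in\mathcal P$ satisfies*
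$$\|P_{M^2a^2}f\|_{(Ma)}\le CM^{-s_*}(\log M)^J\|f\|_{(a)}.$$

*Proof.* Normalize $\|f\|_{(a)}=1$. Put $P=P_{M^2a^2}$ and $S=\iota^*\bar P_{M^2}\iota\,\Pi_{\le n_0}$.

On functions supported in a box of side $O(\sqrt M)$, $p_{M^2}$ has $L^2$ norm at most $CM^{-d/4}$. By Lemma 4, $(P-S)\mathsf E_{\sqrt Ma}$ therefore has $L^2$ norm at most $(CM^{-d/4})^{n_0}+o(1)$. Its $L^{2p}$ norm is at most $C(n_0,p)$. By Riesz–Thorin, we can choose $n_0=n_0(p)$ so that its $L^p$ norm is at most $CM^{-s_*}$ for large $a$. Moreover $\|(P-S)(1-\mathsf E_{\sqrt Ma})f\|_p\le CM^{-J/2}$.

To bound $Sf$, let $K_n=(\iota f)_n$, and let $m\ge0$ be the least integer with $nd/2+m\ge s_*$. The moments of $K_n$ of order less than $m$ vanish, since averaging a polynomial over cells preserves its degree. Taylor expansion of the heat kernel gives, for $n\le n_0$ and $J$ large,
$$\|p_{M^2}^{\otimes n}K_n\|_2\le CM^{-nd/2-m}\int|x|^m|K_n|\le CM^{-s_*}.$$
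Hence $\|Pf\|_p\le CM^{-s_*}$.

This bounds the weighted tails for $R\le C\log M$. For larger $R$, split $f$ at radius $RMa/2$. Lemma 3 then gives $\|(1-\mathsf E_{RMa})Pf\|_p\le C(RM)^{-J}+Ce^{-cR}$. ∎

### 2.3 Proof of Theorem 2

Choose $s'<s_*$ and $\gamma>0$ with $s'':=s'/(1+\gamma)>s$. Let $a_k=M^ka_0$, with $M$ and then $a_0$ large integers. Set
$$\mathcal I_af=\int_0^{a^2}P_t^\Lambda f\,dt,\qquad \Lambda=\Lambda_{a^{1+\gamma}/2}.$$
Suppose $f$ is supported in $\Lambda_{a^{1+\gamma}/4}$. By Lemma 3, $e_t=(\mathcal L-\mathcal L_\Lambda)P_t^\Lambda f$ has $L^p$ norm at most $Ce^{-ca^\gamma}\|f\|_p$. Duhamel's formula and Lemma 3 give
$$\|f+\mathcal L\mathcal I_af-P_{a^2}f\|_{(a)}=\Big\|\int_0^{a^2}(1-P_{a^2-t})e_t\,dt\Big\|_{(a)}=o(1)\|f\|_p .\tag{3}$$

We work componentwise. Let $\mathcal C_k$ be the space of functions supported in $\Lambda_{a_k^{1+\gamma}}$ that have mean zero at every density and, if $d\ge2$, are odd. Then $j_i\in\mathcal C_0$. Fix $r\in\mathcal C_k$ and put $a=a_k$.

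*Translation-invariant moments.* Let $\mathcal P^0\subset\mathcal P$ consist of the polynomials invariant under simultaneous translation of all points. All of them are even:

- For $n\le1$ they are constant.
- For $n=2$ they are even functions of $x_1-x_2$, by symmetry.
- For $n\ge3$ they have degree at most $2$ and no linear part.

So for $d\ge2$ the moments of $r$ vanish on $\mathcal P^0$. In this case put $H=0$.

For $d=1$, $\mathcal P^0$ is spanned by constants and by $Q_n=\sum_{i<i'}(x_i-x_{i'})^2$ for $n=2,3,4$. The moments against constants vanish, being multiples of derivatives of $\rho\mapsto E_\rho r$. Let $G_n=a^{-n/2}\sum_{A\subset\Lambda_a,|A|=n}\bar\eta_A$. By (3) and Lemmas 3 and 4, the matrix $\mathfrak m_{Q_{n'}}(\mathcal L\mathcal I_aG_n)$ converges as $a\to\infty$ to a diagonal matrix. The diagonal is positive, because the heat flow increases the $Q_n$-moment of a positive kernel. So there is a unique combination $H$ of the $\mathcal I_aG_n$ such that the moments of $r+\mathcal LH$ vanish on $\mathcal P^0$. It satisfies $\|\mathcal LH\|_{(a)}+a^{-2}\|H\|_p\le C\|r\|_{(a)}$.

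*The remaining moments.* The space $\mathcal P^0$ is the joint kernel of the maps $\delta_iQ=Q(\cdot+e_i)-Q(\cdot-e_i)$. Hence on $\mathcal P$,
$$\mathfrak m_Q(r+\mathcal LH)=\sum_i\mathfrak n_i(\delta_iQ),$$
with functionals $\mathfrak n_i\in\mathcal P^*$ that are linear in $r$ and bounded by $C\|r\|_{(a)}$.

Each $\mathfrak n_i$ is the moment functional of a combination $g_i$ of the functions $a^{-nd/2}\sum_{A\subset\Lambda_a,|A|=n}Q'(A/a)\bar\eta_A$, $Q'\in\mathcal P$. Indeed, the moment matrix of these functions converges to a nondegenerate Gram matrix. Then
$$f=r+\mathcal LH-\sum_i(\tau_{ae_i}-\tau_{-ae_i})g_i$$
has no moments on $\mathcal P$, and $\|f\|_{(a)}+\|g_i\|_p\le C\|r\|_{(a)}$ with $C$ independent of $M$. For $d\ge2$ replace $g_i$ by its even part. This replaces $f$ by its odd part and preserves these properties.

*Iteration.* Apply this construction to $r=r_k$, and set
$$g_{k,i}=g_i,\qquad F_k=H+\mathcal I_{a_{k+1}}f,\qquad r_{k+1}=f+\mathcal L\mathcal I_{a_{k+1}}f .$$
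Then (1) holds, and $r_{k+1}=\mathcal T_{k,\rho}r_k$ for a linear map $\mathcal T_{k,\rho}:\mathcal C_k\to\mathcal C_{k+1}$. By Lemma 5 and (3), this map has norm at most $M^{-s'}$.

The map depends on $\rho$ only through the moments and the explicit polynomials above. For fixed $f$ we have $\partial_\rho f_A=\sum_{z\notin A}f_{A\cup z}$. Thus $\partial_\rho\mathfrak m_Q=a^{d/2}\mathfrak m_{Q^+}$, where $Q^+(A)=\sum_{z\in A}Q(A\setminus z)$. Differentiating the explicit polynomials also costs $a^{d/2}$. For $J$ large this gives $\|\partial_\rho^m\mathcal T_{k,\rho}\|\le C_Ma_k^{md/2}$ for $m\le m_0$. Leibniz' rule and induction on $m$ yield
$$\|\partial_\rho^mr_k\|_{(a_k)}\le Ca_k^{-s'+md/2}.$$

With $\ell_k=\lceil a_{k+1}^{1+\gamma}\rceil$, the first three bounds in (2) follow, with $s''$ in place of $s$. By (1),
$$\sum_b\|\pi_b\partial^m_\rho F_k\|_2^2\le2\|\partial^m_\rho F_k\|_2\|\mathcal L\partial^m_\rho F_k\|_2\le C\ell_k^{2-2s''+md}.$$
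Cauchy–Schwarz gives the last bound in (2) with $(q,s)$ replaced by $(2,s'')$. Interpolating with the trivial $L^4$ bound gives it for $s$ and some $q>2$. ∎

### 2.4 Identification of the coefficients

Put $\xi^K=\xi^0+\sum_{k<K}\mathsf dF_k$, $h_i=\sum_{k<K}2a_kg_{k,i}$ and $\vartheta=s_*-s$. Let $\partial'$ denote differentiation in the density of the measure only, with the integrand held fixed.

**Lemma 6.** *We have $|\mathcal E_\rho(\xi^K,\xi^K)-\sigma(\rho)|\le C\ell_K^{-2d-4+2\vartheta}$, and*
$$|\partial'\mathcal E_\rho(\xi^K,\xi^K)-\sigma'(\rho)|+|\partial'E_\rho h_i+D(\rho)e_i|+|\partial'E_\rho[\partial_\rho h_i]|\le C\ell_K^{-d/2-2+\vartheta}.$$

*Proof.* By (2), $\xi^k$ and $\partial_\rho\xi^k$ converge in $L^2$, at rates $\ell_k^{-d-2+\vartheta}$ and $\ell_k^{-d/2-2+\vartheta}$. For local $G$, reversibility and (1) give
$$\mathcal E_\rho(\xi^k,\mathsf dG)=-\sum_xE_\rho[\tau_xr_k\otimes G]\to0 .$$
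The same holds with $\partial_\rho\xi^k$ and $\partial_\rho r_k$, since $s>3d/2$.

Thus $\lim\xi^k$ is the minimizer defining $\sigma$, and Pythagoras' theorem gives the first claim. The limit of $\partial_\rho\xi^k$ lies in the closure of $\{\mathsf dG\}$ and is orthogonal to it, so it is zero.

The derivative $\partial'$ inserts the factor $\sum_x\bar\eta_x/\chi$, summed over the support. So $\partial'\mathcal E_\rho(\xi^k,\xi^k)$ has increments $O(\ell_k^{-d/2-2+\vartheta})$. It differs from the total derivative by $O(\|\partial_\rho\xi^k\|_2)$, so its limit is $\sigma'$.

Finally, sum (1) over $k<K$ and integrate against $\sum_xx_i(\eta_x-\rho')$ under $\mathrm{Ber}_{\rho'}$:
$$\chi(\rho')\,\partial_{\rho'}E_{\rho'}h_i=-\mathcal E_{\rho'}(\xi^K,\xi^0)e_i-E_{\rho'}\Big[r_K\sum_xx_i(\eta_x-\rho')\Big].$$
Evaluate this identity and its $\rho$-derivative at $\rho'=\rho$. The linear function has norm $O(\ell_K^{d/2+1})$ on $\Lambda_{\ell_K}$, so the last two bounds follow. ∎

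## 3. Corrected observables

From now on $d\le3$, and the interior of $I$ contains the range of $\rho$. Fix a small $\kappa>0$. Apply Theorem 2 with $s=s_*-\kappa^2$, $m_0=11$ and $p$ large in terms of $\kappa$. Write $A\lesssim B$ for $A\le C'N^{C\kappa^2}B$, where $C$ depends only on $d$. Put
$$\mathfrak e=N^{\beta+4\kappa}\ll N^{d/2},\qquad L=\ell_K,\quad\text{where }\ell_K\le N^{1/(d+1)}<\ell_{K+1}.$$
Note that $L^{d/2+1}/N\le N^{-1/4}$.

All bounds are uniform in $t\le T$. We abbreviate $\nu=\nu^N_t$ and $\rho_x=\rho(t,x/N)$, and put $\omega_x=(\eta_x-\rho_x)/\chi(\rho_x)$.

We often use the following change of measure. Suppose two product measures with densities in $I$ differ by $O(\ell^{-d/2})$ at each site of $\Lambda_{C\ell}$. Then their relative density on that box has bounded moments of every order. So $L^{q}$ bounds transfer from one to the other, with an arbitrarily small loss in $q$.

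### 3.1 Truncation

Let $f$ be one of $F_k,g_{k,i},r_k$ with $k\le K$. Let $n_f$ be its nominal size, which is $\ell_k^{2-s}$ for $F_k$ and $\ell_k^{-s}$ otherwise. Take a smooth partition of unity $(\zeta_n)$ of $I$, with supports $I_n$ of length $O(\ell_k^{-d/2})$. Set $\hat f=\sum_n\zeta_n(\rho)1_{E_n}f$, where
$$E_n=\Big\{\max_{m\le10}\sup_{\rho\in I_n}\ell_k^{-md/2}|\partial_\rho^mf|\le N^{\kappa^2}n_f\Big\}.$$
Sobolev's inequality on $I_n$, change of measure and (2) give $\mathrm{Ber}_\rho(E_n^c)\le CN^{-\kappa^2p/2}$ for $\rho\in I_n$. Hence, for $m\le 10$,
$$\|\partial_\rho^m\hat f\|_\infty\lesssim n_f\ell_k^{md/2},\qquad\|\partial_\rho^m(\hat f-f)\|_4\le CN^{-100}.\tag{4}$$
The bounds (2) and the parities persist.

From $\hat r_k$ we further subtract its conditional mean given the particle number in $\Lambda_{\ell_k}$. This conditional mean vanishes for $r_k$, so (4) still holds. We take $\hat r_0=j$ and put $\hat F=\sum_{k<K}\hat F_k$.

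The truncated functions satisfy (1) up to an error with zero canonical means in $\Lambda^k=\Lambda_{2\ell_{k+1}}$. Write this error as $\mathcal L_{\Lambda^k}G_k$. Then
$$j+\mathcal L\hat F=\sum_{k<K}\sum_i(\tau_{a_ke_i}-\tau_{-a_ke_i})\hat g_{k,i}+\hat r_K+\sum_{k<K}\mathcal L_{\Lambda^k}G_k .\tag{5}$$
Apply (I2) in $L^\infty$ to $G_k-\hat F_k$, and in $L^2$ to $G_k$. With (4) and interpolation this gives
$$\|G_k\|_\infty\lesssim\ell_k^{-3d/2-1},\qquad\|G_k\|_4\le N^{-30}.\tag{6}$$

For $\mathbf y\in\mathbb T^d$, $\hat F(\mathbf y)$ means $\hat F$ at the parameter $\rho(t,\mathbf y)$, and likewise for the other functions. For smooth $\phi(t,\mathbf y)$ define
$$W^\phi=\sum_x\phi(x/N)\eta_x+\Phi^\phi,\qquad\Phi^\phi=\frac1N\sum_x\tau_x(\nabla\phi\cdot\hat F)(x/N).$$
Let $\lambda=\log\frac\rho{1-\rho}$ and $\Phi=\Phi^\lambda-E_\nu\Phi^\lambda$. The corrected local equilibrium is
$$\tilde\nu=\tilde\nu_t\propto e^{W^\lambda}\propto e^{\Phi}\nu .$$
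For an observable $X$ put
$$\alpha_y(X)=E_\nu[\omega_yX],\qquad\langle X\rangle=E_\nu[X(1+\Phi)].$$

### 3.2 Freezing coefficients

Call $X=\sum_{k\le K}\sum_xv_{k,x}$ **admissible** if $v_{k,x}$ is supported in $x+\Lambda_{C\ell_k}$ and
$$\|v_{k,x}\|_\infty\lesssim\ell_k^{-d/2-1},\qquad\|v_{k,x}\|_{L^2(\nu)}\le C\ell_k^{-d-1/4}.\tag{7}$$
The second bound has no loss in $N$. This is what keeps the Gronwall constant bounded in Section 5.

Most of our observables have the form $X=\sum_x\tau_xv(x/N,1/N)$. Here $v(\mathbf y,\varepsilon)$ is defined on $\{0,1\}^{\mathbb Z^d}$ for $|\varepsilon|\le1/N$, by replacing $1/N$ with $\varepsilon$ and evaluating all profiles at $\mathbf y+\varepsilon z$. Let $\nu^{\mathbf y,\varepsilon}$ be the corresponding product measure.

Call $v=\sum_{k\le K}v_k$ **regular** if $v_k$ is supported in $\Lambda_{C\ell_k}$, $\|v_k\|_\infty\lesssim\ell_k^{-d/2-1}$, and for some $q'>2$ and all $m+n\le5$,
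$$\|\partial_{\mathbf y}^m\partial_\varepsilon^nv_k\|_{L^{q'}(\mathrm{Ber}_{\rho(\mathbf y)})}\le C\ell_k^{-d-2+C\kappa^2}\,\ell_k^{md/2+n(d/2+1)}.\tag{8}$$
Thus $\partial_{\mathbf y}$ costs $\ell_k^{d/2}$ and $\partial_\varepsilon$ costs $\ell_k^{d/2+1}$. Derivatives falling on $\nu^{\mathbf y,\varepsilon}$ have the same costs, since they insert sums of independent centered variables. Call $v$ **even** if $v(\mathbf y,-\varepsilon)=v(\mathbf y,\varepsilon)^\vee$.

**Lemma 7.** *If $v$ is regular, then $X$ is admissible, and the following hold.*

*(a) $\alpha_y(X)=\partial'E_{\rho_y}v(y/N,0)+O(1/N)$. The error from $v_k$ is $O(N^{-1}\ell_k^{-1+C\kappa^2})$.*

*(b) If $d=1$ or $v$ is even, then $E_\nu X$ and $\langle X\rangle$ both equal $\sum_xE_{\rho_x}v(x/N,0)+O(\mathfrak e)$.*

*Proof.* Admissibility follows by change of measure.

(a) Put $b_z(\mathbf y,\varepsilon)=\nu^{\mathbf y,\varepsilon}(\omega_zv_k)$. The contribution of $v_k$ to $\alpha_y$ is $\sum_zb_z(\mathbf y-\varepsilon z,\varepsilon)$ at $(\mathbf y,\varepsilon)=(y/N,1/N)$. By Bessel's inequality, $\sum_z|b_z|\le C\ell_k^{-d/2-2+C\kappa^2}$, and derivatives obey this bound with the costs above.

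Taylor expand around $(\mathbf y,0)$. Each order gains a factor $\ell_k^{d/2+1}/N\le N^{-1/4}$. In the remainder of order five we estimate each $z$ separately, which loses at most $\ell_k^d\le N$. The term of order zero is $\partial'Ev_k$.

(b) The function $\varepsilon\mapsto\nu^{\mathbf y,\varepsilon}(v)$ has first and second derivatives $\lesssim1$, and it is even if $v$ is even. This proves the claim for $E_\nu X$.

The covariance of $v$ with $\Phi$ equals $\varepsilon\Gamma(\varepsilon)$, where
$$\Gamma(\varepsilon)=\sum_{k,k',z}\mathrm{Cov}_{\nu^{\mathbf y,\varepsilon}}\big(v_k,\ \tau_z(\nabla\lambda\cdot\hat F_{k'})(\mathbf y+\varepsilon z)\big).$$
Only $|z|\le C\bar\ell$ contributes, where $\bar\ell=\ell_k\vee\ell_{k'}$. So $|\Gamma|\lesssim1$, which suffices for $d=1$. Moreover
$$|\Gamma'|\lesssim\sum_{k,k'}\ell_k^{-d-2}\ell_{k'}^{-3d/2-1}\bar\ell^{\,3d/2+1}\lesssim L^{(d/2-1)_+}.$$
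For $d\ge2$ and $v$ even, $\Gamma(0)=0$ because $\hat F$ is odd. The total error is then $\lesssim N^{d-2}L^{d/2-1}\le N^\beta$. ∎

We apply the lemma to the following families.

**Bond terms.** For $b\ni0$, the family $\varepsilon^{-1}\pi_bW^\phi$ is regular. Its $k$-th corrector piece is $\sum_z\pi_b\tau_z(\nabla\phi\cdot\hat F_k)(\mathbf y+\varepsilon z)$, and the supremum bound follows from (4). For (8), Taylor expand in $\varepsilon z$. The terms of order at most three are bounded by the last estimate in (2). The remainder gains $N^{-1}\le\ell_k^{-d-1}$, so it can be bounded term by term. In particular,
$$|\pi_bW^\phi|\lesssim1/N.\tag{9}$$

These pieces also satisfy (8) in $L^{p/4}$, with $\ell_k^{-1}$ in place of $\ell_k^{-d-2+C\kappa^2}$. Telescoping in $k$ and using Hölder's inequality therefore shows that a smooth function of $\varepsilon$, $\varepsilon^{-1}\pi_bW^\phi$ and $\varepsilon^{-1}\pi_bW^\lambda$ is regular, provided its derivatives grow polynomially on the range (9). It may also depend on finitely many further occupation variables. If half of each bond is assigned to each endpoint, the bond families used below are even for $d\ge2$.

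**Time derivatives.** The family $\partial_t\phi\,\eta_0+\varepsilon\,\partial_t(\nabla\phi\cdot\hat F)$ of $\partial_tW^\phi$ is regular by (2) and (4). So is the family of $\Phi^\phi$. Both are even for $d\ge2$.

### 3.3 The two drifts

Define
$$V=\frac{(N^2\mathcal L-\partial_t)\tilde\nu}{\tilde\nu},$$
$$X^\phi=(\partial_t+N^2\mathcal L)W^\phi-\frac d{dt}\sum_x\phi(x/N)\rho_x-\sum_x(\partial_t+\mathcal A_t)\phi(x/N)\,(\eta_x-\rho_x),$$
$$\Theta_b^\phi=\sum_{k<K}\ \sum_{x:\,b\subset x+\Lambda^k}c_b\pi_b\tau_x(\nabla\phi\cdot G_k)(x/N).$$

**Lemma 8.** *Up to additive constants, $X^\phi-N\sum_b\Theta^\phi_b$ and $V-N\sum_b\Theta^\lambda_b$ are admissible, and each satisfies $\sum_y\alpha_y^2\le C\mathfrak e$. Moreover $\langle X^\phi\rangle=O(\mathfrak e)$.*

*Proof.* By Taylor's formula, $N^2\mathcal LW^\phi$ equals $N\sum_x\tau_x(\nabla\phi\cdot(j+\mathcal L\hat F))(x/N)$ plus a regular observable whose family vanishes at $\varepsilon=0$. Insert (5). Its last term gives $N\sum_b\Theta_b^\phi$.

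Summation by parts turns the $\hat g$ terms into the regular family
$$v_k=-a_k\sum_i\int_{-1}^1\partial_i(\nabla\phi\cdot\hat g_{k,i})(\mathbf y+\theta\varepsilon a_ke_i)\,d\theta .$$
By Lemma 6 and (4), $\partial'Ev(\mathbf y,0)$ equals $\mathcal A_t\phi(\mathbf y)$ up to an error $\lesssim L^{-d/2-2}$.

The term $N\nabla\phi\cdot\hat r_K$ has nominal size $NL^{-s}\le CL^{-d/2-2+\kappa^2}$, so it is admissible since $d\le3$. It is $O(L^{d/2})$ times a regular family with mean zero at every density. By Lemma 7(a), its coefficients $\alpha_y$ are $\lesssim L^{d/2-1}/N\lesssim L^{-d/2-2}$.

Hence the admissible part of $X^\phi$ has $|\alpha_y|\lesssim N^{-1}+L^{-d/2-2}$. This suffices, because $N^{d-2}+N^dL^{-d-4}\le CN^\beta$.

Next,
$$V=(N^2\mathcal L-\partial_t)W^\lambda+N^2\sum_bc_b\big(e^{\pi_bW^\lambda}-1-\pi_bW^\lambda\big)+\text{const}.$$
The bond sum is regular. By Lemmas 6 and 7(a), up to the same error, the admissible part of $V$ has
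$$\alpha_y=D:\nabla^2\lambda-\partial_t\lambda+\nabla\lambda\cdot\sigma'\nabla\lambda .$$
This vanishes, because $\chi\,\partial_t\lambda=\nabla\cdot(\sigma\nabla\lambda)$ and $\nabla\rho=\chi\nabla\lambda$.

Finally let $U=\sum_x\lambda(x/N)\eta_x$. The change of variables $\eta\to\eta^b$ gives the exact identity
$$\langle N^2\mathcal LW^\phi\rangle=\frac{N^2}2\sum_b\Big(\big\langle c_b\,\pi_bW^\phi\,(1-e^{\pi_bU})\big\rangle-E_\nu\big[c_b\,\pi_bW^\phi\,e^{\pi_bU}\pi_b\Phi\big]\Big).$$
By Lemmas 7(b) and 6, this equals $-\sum_x(\nabla\phi\cdot\sigma\nabla\lambda)(x/N)+O(\mathfrak e)$. By Lemma 7(b) again, $\langle\partial_tW^\phi\rangle=\sum_x\partial_t\phi(x/N)\rho_x+O(\mathfrak e)$, and the last sum in $X^\phi$ contributes $O(\mathfrak e)$. The main terms cancel by the hydrodynamic equation, since Riemann sums of smooth periodic functions have error $O(N^{-2})$. ∎

## 4. A replacement inequality

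Put
$$m_k=\ell_k^{d/2-1},\qquad R=N^{1-\kappa}L^{-(d/2-1)_+},\qquad\delta=N^{-\kappa}L^{1-d},\qquad\mathfrak u=R^d\delta^2 .$$
For $d=1,2,3$, $\mathfrak u$ is of order $N^{1-3\kappa}$, $N^{4/3-4\kappa}$, $N^{13/8-5\kappa}$. Therefore
$$\mathfrak u\gg N^{d/2},\qquad(N/R)^d\log N\le\mathfrak e,\qquad L\ll R\ll N.$$
Partition the torus into boxes $B$ with sides in $[R,2R]$. Let $\omega^B$ be the average of $\omega$ over $B$, and define the good event $\mathcal G=\{\max_B|\omega^B|\le\delta\}$. Hoeffding's inequality gives $\nu(\mathcal G^c)\le e^{-c\mathfrak u}$.

Call $\mathcal R\ge0$ **tame** if $\mathcal R\le N^C$ and $\log E_\nu\exp(c\mathcal R1_{\mathcal G})\le C\mathfrak e$, for constants $c,C>0$ independent of $N$. Let $\mathcal D(f)=\sum_b\int c_b(\pi_bf)^2d\tilde\nu$. Call $X$ **negligible** if for every fixed $\theta>0$ there is a tame $\mathcal R$ with
$$\Big|\int Xf^2d\tilde\nu\Big|\le\theta N^2\mathcal D(f)+\int\mathcal Rf^2d\tilde\nu\qquad\text{for all }f .$$
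Both classes are closed under finite sums.

**Proposition 9.** *If $X$ is admissible and $\sum_y\alpha_y(X)^2\le C\mathfrak e$, then $X-\langle X\rangle$ is negligible.*

We use three elementary facts. Below, $\psi_1$ and $\psi_2$ denote the exponential and Gaussian Orlicz norms under $\nu$. Suppose the torus is cut into $n$ boxes $Q$ of comparable sides, and $T_Q$ depends only on a fixed dilate of $Q$. Splitting the boxes into boundedly many independent classes gives the first two facts.

**(E1)** $\|\sum_Q(T_Q-E_\nu T_Q)\|_{\psi_2}^2\le C\sum_Q\|T_Q\|_{\psi_2}^2$.

**(E2)** If $\|T_Q\|_{\psi_1}\le\mathsf t\le N^{-\kappa/2}$ and $|\theta|\le N^{\kappa/4}$, then $\log E_\nu\exp(\theta\sum_Q(T_Q-E_\nu T_Q))\le C\theta^2n\mathsf t^2$.

**(E3)** Let $\mathcal I_b$ be the $\sigma$-field of events invariant under $\eta\to\eta^b$. If $E_{\tilde\nu}[\zeta_b|\mathcal I_b]=0$ for all $b$, then
$$\Big|\int\sum_b\zeta_bf^2d\tilde\nu\Big|\le\theta N^2\mathcal D(f)+\frac C{\theta N^2}\int\sum_b\zeta_b^2f^2d\tilde\nu .$$
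For (E3), write $\int\zeta_bf^2d\tilde\nu=-\frac12\int\zeta_b\,\pi_b(f^2)\,d\tilde\nu$, and use Young's inequality and (9).

*Proof of Proposition 9.*

**Step 1: martingale decomposition.** Reveal the sites in the support of $v_{k,x}$ in lexicographic order. Each martingale increment is a predictable multiple of some $\omega_y$. Summing over $x$ and centering the coefficients gives
$$X-E_\nu X=\sum_y\alpha_y(\eta_y-\rho_y)+\sum_yu_y\omega_y,\qquad u_y=\sum_ku_{k,y}.$$
Here $E_\nu u_{k,y}=0$, and $u_{k,y}$ depends only on sites within $C\ell_k$ of $y$ that precede $y$. The absolute value of the first sum is tame by (E1).

For a box $Q$ of side comparable to $\ell_k$, let $S_{k,Q}^2=\sum_{y\in Q}u_{k,y}^2$. Before centering, this is bounded by a constant times the predictable quadratic variation of the sum of the $v_{k,x}$ with $x$ near $Q$. Burkholder's inequality and (7) give
$$\|S_{k,Q}\|_{\psi_2}\lesssim m_k,\qquad E_\nu S_{k,Q}^2\le C\ell_k^{-1/2}.\tag{10}$$
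By Cauchy–Schwarz in each box and (E1), for deterministic weights $w_y$,
$$\Big\|\sum_yw_yu_{k,y}\Big\|_{\psi_2}\lesssim m_k\|w\|_{\ell^2}.\tag{11}$$

For each $y$ choose a box $B(y)\subset y+[R,5R]^d$ of the partition. Join $y$ to each point of $B(y)$ by a monotone lattice path close to the straight segment, and average these paths. This gives a unit flow $\varphi_y$ supported in $y+[0,5R]^d$, with $|\varphi_y(b)|\le C(1+|b-y|)^{1-d}$. For $b=(x,x+e_i)$ put $\nabla_b\omega=\omega_x-\omega_{x+e_i}$. Then
$$\sum_yu_y\omega_y=\sum_yu_y\omega^{B(y)}+\sum_bh_b\nabla_b\omega,\qquad h_b=\sum_y\varphi_y(b)u_y .\tag{12}$$
The flow from $y$ visits no site on which $u_y$ depends. So $h_b$ does not depend on the two occupations on $b$.

**Step 2: the block term.** Let $(\theta_B)$ be deterministic with $|\theta_B|\le2\delta$. We claim that
$$\log E_\nu\exp\sum_y\theta_{B(y)}u_y\le C_1\sum_B|B|\theta_B^2,\tag{13}$$
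with $C_1$ independent of $N$.

Apply Hölder's inequality over $k$ and over the independent classes of boxes, with exponents $p_k\le C(k+1)^2$. The centered variable $Z=p_k\sum_{y\in Q}\theta_{B(y)}u_{k,y}$ satisfies $|Z|\le wS_{k,Q}$, where $w^2=p_k^2\sum_{y\in Q}\theta_{B(y)}^2$. By the choice of $\delta$, $wm_k\lesssim N^{-\kappa}$. So (10) gives
$$\log E_\nu e^Z\le E_\nu Z^2e^{|Z|}\le Cw^2\ell_k^{-1/2}.$$
Since $\sum_kp_k\ell_k^{-1/2}\le C$, (13) follows.

Let $\mathcal M$ be the maximum of $|\sum_y\theta_{B(y)}u_y|-C_1\sum_B|B|\theta_B^2$ over such $\theta$ with entries in $N^{-10}\mathbb Z$. There are at most $e^{C\mathfrak e}$ choices, so $\log E_\nu e^{\mathcal M}\le C\mathfrak e$. On $\mathcal G$, rounding $\omega^B$ gives
$$\Big|\sum_yu_y\omega^{B(y)}\Big|\le\mathcal M+C\sum_B|B|(\omega^B)^2+1 .$$
The variables $|B|^{1/2}\omega^B$ are independent and sub-Gaussian, and there are at most $\mathfrak e$ of them. Hence the left side is tame.

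**Step 3: the energy of the flux.** We show that
$$\log E_\nu\exp\Big(N^{-2}\sum_bh_b^2\Big)\le C\mathfrak e .\tag{14}$$
Split $h_b$ according to $k$. Split each piece into a near part, $|b-y|<C\ell_k$, and dyadic parts, $\varrho\le|b-y|<2\varrho$ with $C\ell_k\le\varrho\le CR$. There are $O(\log^2N)$ parts. By Cauchy–Schwarz, Hölder and (E2), it suffices to bound the energy of each part by a sum $\sum_QT_Q$ with $\mathsf t\le N^{-\kappa/2}$ and $n\mathsf t\lesssim N^\beta$.

For a near part, Schur's test gives the bound $CN^{-2}\ell_k^2\sum_QS_{k,Q}^2$. Thus $\mathsf t\lesssim\ell_k^d/N^2$ and $n\mathsf t\lesssim N^{d-2}$.

A dyadic part has $\psi_2$ norm $\lesssim m_k\varrho^{1-d/2}$ by (11). Grouping the bonds in boxes of side $\varrho$ gives
$$\mathsf t\lesssim(m_k\varrho/N)^2\lesssim N^{-2\kappa},\qquad n\mathsf t\lesssim N^{d-2}m_k^2\varrho^{2-d}\lesssim N^\beta.\tag{15}$$
This proves (14).

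**Step 4: integration by parts.** Put $z_b=E_{\tilde\nu}[\nabla_b\omega|\mathcal I_b]$. By (E3) and (14), $\sum_bh_b(\nabla_b\omega-z_b)$ is negligible.

The conditional law given $\mathcal I_b$ has at most two atoms. Expanding it in $\pi_b\Phi$ gives
$$z_b=z_b^0+z_b^1+O(|\pi_b\Phi|^2),\qquad z_b^0=E_\nu[\nabla_b\omega|\mathcal I_b],\qquad z_b^1=\mathrm{Cov}_\nu(\nabla_b\omega,\Phi\,|\,\mathcal I_b).$$
The function $z_b^0$ is centered, is $O(1/N)$, and depends only on the occupations on $b$. The function $z_b^1$ is $\pi_b\Phi$ times a bounded function of these occupations.

Changing one occupation changes $\Phi$ by $\lesssim1/N$. Also, $\alpha_x(\Phi)$ is the value at $x/N$ of a function with gradient $\lesssim N^{-1}\sum_k\ell_k^{3d/2+2-s}\lesssim N^{-1}$. Therefore
$$|E_\nu z_b^1|=|\alpha_x(\Phi)-\alpha_{x+e_i}(\Phi)-E_\nu z_b^0\Phi|\lesssim N^{-2}.$$
Put $\bar z_b=z_b^0+z_b^1-E_\nu z_b^1$, so that $|z_b-\bar z_b|\lesssim N^{-2}$. Then $\sum_b|h_b||z_b-\bar z_b|\le N^{-2}\sum_bh_b^2+C\mathfrak e$, which is tame.

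It remains to treat $\mathsf T=\sum_bh_b\bar z_b$.

**Step 5: $|\mathsf T-E_\nu\mathsf T|$ is tame.** Write $\bar z_b=\sum_{k'}\bar z_{k',b}$, with centered pieces of range $C\ell_{k'}$ and supremum norm $\lesssim N^{-1}\ell_{k'}^{-d/2-1}$. By (E1),
$$\Big\|\sum_bw_b\bar z_{k',b}\Big\|_{\psi_2}\lesssim(N\ell_{k'})^{-1}\|w\|_{\ell^2}.\tag{16}$$
Fix $k,k'$ and let $\bar\ell=\ell_k\vee\ell_{k'}$. Split the flow into a near part, $|b-y|<C\bar\ell$, and dyadic parts. For each part put
$$T_Q=\sum_{y\in Q}u_{k,y}\sum_b\varphi_y(b)\bar z_{k',b}.$$
By (E2) and Hölder, it suffices to show $\mathsf t\le N^{-\kappa/2}$ and $n\mathsf t^2\lesssim N^\beta$.

For the near part use boxes of side $\bar\ell$. The near flow has $\ell^2$ norm $\lesssim\bar\ell^{(1-d/2)_+}$. Cauchy–Schwarz in $y$, (10) and (16) give
$$\mathsf t\lesssim\frac{\bar\ell^{d/2}}{\ell_k}\cdot\frac{\bar\ell^{d/2}\,\bar\ell^{(1-d/2)_+}}{N\ell_{k'}}\le N^{-1/2},\qquad n\mathsf t^2\lesssim N^{d-2}\bar\ell^{(d-2)_+}\le N^\beta .$$

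For a dyadic part use boxes of side about $\varrho/4$. The $u_{k,y}$ occurring in $T_Q$ are then independent of the $\bar z_{k',b}$ occurring in it. Condition on the former and apply (16). The squared $\ell^2$ norm of the random weights has $\psi_1$ norm $\lesssim m_k^2\varrho^2$, by (11). Hence $\mathsf t\lesssim m_k\varrho/N\lesssim N^{-\kappa}$, and $n\mathsf t^2\lesssim N^\beta$ as in (15).

**Step 6: the constant.** We have shown that $X-E_\nu X-E_\nu\mathsf T$ is negligible. Since $h_b$ is centered and independent of the occupations on $b$,
$$E_\nu\mathsf T=\sum_bE_\nu[h_b\,\nabla_b\omega\,\Phi]-\sum_bE_\nu[h_bz_b^0\Phi].$$
The last sum is $\lesssim N^{-2}\sum_bE_\nu|h_b|$, so it is $O(\mathfrak e)$ by (14).

No local term of $\Phi$ meets both $B(y)$ and the support of $u_y$. So the block term in (12) is orthogonal to $\Phi$. Finally, (E1) and (4) give
$$\|\Phi^\phi-E_\nu\Phi^\phi\|_{\psi_2}\lesssim N^{d/2-1}.\tag{17}$$
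So the linear part of $X$ has covariance $O(\mathfrak e)$ with $\Phi$. Therefore $E_\nu\mathsf T=E_\nu[X\Phi]+O(\mathfrak e)$. ∎

**Corollary 10.** *$X^\phi$ and $V$ are negligible.*

*Proof.* We have $\Theta_b(\eta^b)=-\Theta_b(\eta)$, and $|\Theta_b|\lesssim1$ by (6). By (9), $N|E_{\tilde\nu}[\Theta_b|\mathcal I_b]|\lesssim|\Theta_b|$. So (E3) gives
$$\Big|\int N\sum_b\Theta_bf^2d\tilde\nu\Big|\le\theta N^2\mathcal D(f)+\int\mathcal Zf^2d\tilde\nu,\qquad\mathcal Z=N^{C\kappa^2}\sum_{k,x,b}|\pi_b\tau_xG_k(x/N)| .$$
By (6), $\mathcal Z$ is admissible and has $L^2(\nu)$ norm at most $N^{-10}$. Proposition 9 shows that $\mathcal Z$ is negligible, and hence so is $N\sum_b\Theta_b$. Also $\langle N\sum_b\Theta_b\rangle=O(1)$.

Lemma 8 and Proposition 9 now show that $X^\phi$ and $V-\langle V\rangle$ are negligible. By (17),
$$\|g\|_{L^2(\tilde\nu)}\le e^{C\mathfrak e}\|g\|_{L^4(\nu)},\qquad\|d\nu/d\tilde\nu\|_{L^2(\tilde\nu)}\le e^{C\mathfrak e}.\tag{18}$$
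By Jensen's inequality and $\nu(\mathcal G^c)\le e^{-c\mathfrak u}$, every tame function therefore has $\tilde\nu$-mean $O(\mathfrak e)$. Since $\int Vd\tilde\nu=0$, taking $f=1$ gives $\langle V\rangle=O(\mathfrak e)$. ∎

## 5. A pathwise Gronwall argument

Let $\mathbb P$ be the law of the process started from $\nu_0^N$.

**Proposition 11.** *Let $\mathfrak e\le\Delta\le N^{d/2}$. There is an event $\Omega$ with $\mathbb P(\Omega^c)\le Ce^{-\Delta}$ on which*
$$\sup_{t\le T}\Big|\int_0^tX^\phi(t',\eta(t'))\,dt'\Big|\le C\Delta .$$
*Moreover, for all $t\le T$ and $g\ge0$,*
$$\mathbb E[g(\eta(t))1_\Omega]\le e^{C\Delta}\|g\|_{L^4(\nu_t^N)}.\tag{19}$$

*Proof.* By Corollary 10 there are tame functions $\mathcal R_t$, measurable in $t$ by construction, with
$$\Big|\int Vf^2d\tilde\nu\Big|+2\Big|\int X^\phi f^2d\tilde\nu\Big|\le N^2\mathcal D(f)+\int\mathcal Rf^2d\tilde\nu .$$
Let $Z=\epsilon X^\phi-\mathcal R$ with $\epsilon\in\{0,\pm1\}$. Let $f_t\tilde\nu_t$ solve the Feynman–Kac equation $\partial_t(f\tilde\nu)=(N^2\mathcal L+Z)(f\tilde\nu)$ with initial value $\nu_0^N$. Since $\mathcal L$ is symmetric for counting measure,
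$$\frac d{dt}\int f^2d\tilde\nu=\int(V+2Z)f^2d\tilde\nu-N^2\mathcal D(f)\le0 .$$
Put $\mathcal J(t)=\int_0^t\mathcal R_{t'}(\eta(t'))\,dt'$. With (18) we obtain
$$\mathbb E\Big[\exp\Big(\epsilon\int_0^tX^\phi-\mathcal J(t)\Big)\,g(\eta(t))\Big]\le e^{C\mathfrak e}\|g\|_{L^4(\nu_t^N)}.\tag{20}$$

Take $\epsilon=0$ and $g=e^{c\mathcal S_t}$, where $\mathcal S=\mathcal R1_{\mathcal G}+\mathfrak u1_{\mathcal G^c}$. For small $c$ the right side of (20) is at most $e^{C\mathfrak e}$. Integrate in $t$ and apply Markov's inequality twice. With probability at least $1-Ce^{-\Delta}$,
$$c\,\mathcal S_t(\eta(t))\le\mathcal J(t)+C\Delta\tag{21}$$
for all $t$ outside a set of Lebesgue measure $e^{-\Delta}$.

As long as $\mathcal J(t)\le c\mathfrak u/2$, inequality (21) forces $\eta(t)\in\mathcal G$, and so it reads $\mathcal J'\le C(\mathcal J+\Delta)$. The exceptional times contribute at most $N^Ce^{-\Delta}\le1$ to $\mathcal J$. Since $\Delta\ll\mathfrak u$, Gronwall's lemma shows that $\mathcal J$ never reaches $c\mathfrak u/2$, and that $\mathcal J(T)\le C\Delta$. On this event (20) gives (19).

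Next, (20) with $g=1$ and $\epsilon=\pm1$ gives
$$\mathbb P\Big(\Big|\int_0^tX^\phi\Big|>\mathcal J(t)+C\Delta\Big)\le e^{-2\Delta}.$$
Since $|X^\phi|\le N^C$, a union bound over a polynomially fine time grid completes the proof. ∎

## 6. Proof of Theorem 1

Let $M^\phi$ be the Dynkin martingale of $N^{-d/2}W^\phi$. It is linear in $\phi$. By (9), its jumps are $\lesssim N^{-1-d/2}$ and its bracket is $\lesssim1$.

**Lemma 12.** *Let $\mathfrak e\le\Delta\le N^{d/2}$. Outside an event of $\mathbb P$-probability $Ce^{-\Delta}$, for all $t\le T$,*
$$\Big|Y_t^N(\phi_t)-Y_0^N(\phi_0)-\int_0^tY^N_{t'}\big((\partial_{t'}+\mathcal A_{t'})\phi\big)dt'-M_t^\phi\Big|\le C\Delta N^{-d/2},\tag{22}$$
$$\Big|\langle M^\phi\rangle_t-2\int_0^t\!\!\int_{\mathbb T^d}\nabla\phi\cdot\sigma(\rho)\nabla\phi\Big|\le CN^{-1/8}.\tag{23}$$

*Proof.* The expression in (22) is exactly $N^{-d/2}(\int_0^tX^\phi-\Phi^\phi_t+\Phi_0^\phi)$. The integral is controlled by Proposition 11.

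By Lemma 7(b), $E_\nu\Phi^\phi=O(\mathfrak e)$. By (17) and (19), $\mathbb P(\Omega,\,|\Phi_t^\phi|>C\Delta)\le e^{-2\Delta}$ for each $t$. Take a union bound over a grid of mesh $N^{-10}$. With probability at least $1-e^{-\Delta}$, no grid interval contains more than $\Delta$ jumps. By (9), the bound on $\Phi^\phi$ then extends to all times. This proves (22).

The bracket has density $N^{-d}\mathcal Q$, where $\mathcal Q=\sum_bc_b(N\pi_bW^\phi)^2$ is regular. By Lemmas 6 and 7(b), $E_\nu\mathcal Q=2\sum_x(\nabla\phi\cdot\sigma\nabla\phi)(x/N)+O(\mathfrak e)$. By (E1), $\|\mathcal Q-E_\nu\mathcal Q\|_{\psi_2}\lesssim N^{d/2}$. So (19) gives
$$\mathbb P\big(\Omega,\ |\mathcal Q-E_\nu\mathcal Q|>N^{d-1/8}\text{ at time }t\big)\le\exp(C\Delta-N^{d-1/3})\le e^{-2\Delta}.$$
Fubini's theorem and Markov's inequality give (23). ∎

**Proof of (a).** Choose $\Delta$ with $\mathfrak e+H(\mu^N|\nu_0^N)\ll\Delta\ll N^{d/2}$. By the entropy inequality, events of $\mathbb P$-probability $Ce^{-c\Delta}$ have vanishing probability for the process started from $\mu^N$. So the errors in (22) and (23) tend to zero in probability.

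The martingale central limit theorem, applied conditionally on $\eta(0)$, now shows that the $M^\phi$ converge jointly with $Y^N_0$. The limits are continuous Gaussian martingales independent of $Y_0$, with the brackets in (23).

Given $t$ and $\phi$, let $\phi^{(t)}$ solve $(\partial_{t'}+\mathcal A_{t'})\phi^{(t)}=0$ on $[0,t]$, with final value $\phi$. Then (22) reads
$$Y_t^N(\phi)=Y_0^N(\phi_0^{(t)})+M_t^{\phi^{(t)}}+O(\Delta N^{-d/2}).\tag{24}$$
So the finite-dimensional distributions converge to those of the mild solution of the limiting equation.

For tightness, by Mitoma's criterion [M] it suffices to treat $Y^N(\phi)$ for a fixed $\phi$. By (22), it is enough that $\int_0^TY_t^N(\mathcal A_t\phi)^2dt$ be bounded in probability.

Apply (23) and (24) with final value $\mathcal A_t\phi$, for each $t$. By Fubini, outside an event of $\mathbb P$-probability $Ce^{-\Delta/2}$, they hold for all $t$ except a set of measure $e^{-\Delta/2}$. That set contributes $o(1)$, since $|Y^N|\le CN^{d/2}$. On the remaining times, the initial terms are bounded by $C\|Y_0^N\|_{H^{-m}}$. The martingale terms have bounded second moments on the event (23), by stopping. This proves (a).

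**Proof of (b).** Take $\Delta=\mathfrak e$. All constants depend on only finitely many derivatives of $\phi$. So (23), (24) and linearity give $\mathbb E\,Y_t^N(\phi)^2\le C\|\phi\|_{C^n}^2$ for some fixed $n$. The Riemann-sum error of $\int\rho\phi$ is $O(N^{-2}\|\phi\|_{C^2})$. Summing over Fourier modes gives the first bound for $\alpha>n+d/2$.

By (19), the law of $\eta(t)$ is the sum of a measure with density of norm at most $e^{C\mathfrak e}$ in $L^{4/3}(\nu_t^N)$, and a measure of mass at most $Ce^{-\mathfrak e}$. Every probability measure has entropy at most $CN^d$ relative to $\nu_t^N$. By convexity, the entropy is at most $C\mathfrak e+CN^de^{-\mathfrak e}$. Since $\kappa$ is arbitrarily small, the second bound follows. ∎
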